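\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[3]

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sD}{\mathcal D}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\Res}{Res}

\title[Multiple covers of surfaces]{Multiple covers of surfaces in Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

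\begin{document}

\begin{abstract}
We determine stable pair invariants of 2-dimensional sheaves on Calabi-Yau 4-folds in classes of arbitrary multiplicity. For a class on a projective 4-fold whose surfaces have geometric genus zero and positive self-intersection, we prove a formula of Gopakumar-Vafa type. It expresses every descendent invariant as a sum of iterated residues, weighted by integers attached to the Chern characters of square 2. This covers the surfaces contracted by any flopping contraction. For the multiples of a single such surface of square 2, the generating series are Hankel determinants and solve the Toda equation.

We also solve the theory of every super-rigid local surface $\Tot(N_1\oplus N_2)$, in all degrees and with all descendents. Rational surfaces give determinants, and irrational ruled surfaces give a sum over sets of Bethe roots. For local $\bb P^2$ we obtain a closed formula for the $K$-theoretic series whose first coefficients were computed by Bae, Kool and Park. The proofs rest on a bilinear relation coming from pairs with two sections.
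\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rigid rational curve in a Calabi-Yau 3-fold contributes to the stable pair invariants of Pandharipande and Thomas \cite{PT} in every multiple of its class. These contributions add up to $\prod_{n\ge 1}(1-(-q)^nQ)^n$. This \emph{multiple cover formula} is the genus zero part of the Gopakumar-Vafa formula, which expresses all curve counts through a set of integers. For curves in Calabi-Yau 4-folds a parallel picture was proposed in \cite{CMT} and recently established in \cite{KT}.

Gholampour, Jiang and Lo \cite{GJL}, and independently Bae, Kool and Park \cite{BKP1}, built a \emph{surface counting theory} on a Calabi-Yau 4-fold $X$. Its moduli space $P(v)$ parametrizes a pure 2-dimensional sheaf of class $v$ together with a section that generates it outside a curve. These are the $\mathrm{PT}_1$ pairs of \cite{BKP1}. The invariants are integrals over the Oh-Thomas virtual cycle \cite{OT}.

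The analog of the multiple cover formula has been missing from this theory. On a local surface the class of the zero section is understood \cite[\S 5]{GJL}, \cite[Example 1.11]{BKP2}. In its multiples the sheaves are unstable and have thickened supports. To our knowledge, the available results there are low order terms obtained by toric localization with suitably chosen signs \cite[Example 1.12]{BKP2}, and a conjectural residue prescription for toric surfaces \cite{DP}. In this paper we prove the multiple cover formulas, together with a Gopakumar-Vafa formula in geometric genus zero.

In \S\ref{sec_setup} we fix the 4-folds, the orientations and the descendent insertions. In \S\ref{sec_two} we study pairs with \emph{two sections}. If $H^2(\sO_Z)=0$ for all the surfaces $Z$ involved, their moduli space carries a virtual cycle. It is compact, so localization gives a \emph{bilinear relation} among the ordinary stable pair invariants (\emph{Theorem \ref{thm_bilinear}}).

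In \S\ref{sec_GV} we solve this relation when these surfaces also have positive self-intersection. For every descendent $\varphi$ we find (\emph{Theorem \ref{thm_GV}})
$$\int_{[P(v)]^{\vir}}\varphi=\sum_{\substack{w_1\le\dots\le w_k\\ \sum w_i=v}}\pm\frac{n_{w_1}\cdots n_{w_k}}{|\Aut \mathbf w|}\Res_{z_k=0}\cdots\Res_{z_1=0}\ \varphi\Big(\sum_i w_ie^{z_i}\Big)\frac{\prod_{i<j}(z_j-z_i)^{\lra{w_i,w_j}}}{\prod_i z_i^{\chi(w_i)}}.$$
Here $\lra{\ ,\ }$ is the Euler pairing, the $w_i$ satisfy $\lra{w_i,w_i}=2$, and the $n_w$ are integers independent of $v$ and $\varphi$. The surfaces may be singular, reducible and nonreduced. The hypotheses hold for all surfaces contracted by a semismall morphism (\emph{Corollary \ref{cor_small}}). For the multiples of one surface the formula becomes a Hermitian matrix model (\emph{Corollary \ref{cor_toda}}).

In \S\ref{sec_local} we solve the theory of all \emph{super-rigid} local surfaces $\Tot(N_1\oplus N_2\to S)$. These are the analogs of the resolved conifold, and every surface of Kodaira dimension $-\infty$ occurs. For rational $S$ the integers $n_w$ are coefficients of a power of the eta function (\emph{Theorem \ref{thm_rational}}). If $S$ is ruled over a curve $C$ of genus $g\ge1$, its self-intersection is $2-2g\le 0$ and the answer has a different shape (\emph{Theorem \ref{thm_ruled}}). For $S=\bb P^1\times C$, the series without insertions is
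$$\sum_{A}q^{(1-g)|A|^2}\prod_{(n,\rho)\in A}r\,\nu^{n-1}\Big(n\rho^{n-1}\prod_{j\ge1}(1-\rho^j)^2\Big)^{g-1}\prod_{\{\rho,\rho'\}\subset A}(\rho-\rho')^{2-2g}.$$
Here $A$ runs over the finite sets of pairs $(n,\rho)$ with $n\ge 1$ and $\rho^n=Q$. The variable $r$ records the multiplicity of $S$, the variables $\nu,Q$ record the first Chern class on $S$, and $q$ records the Euler characteristic. In \S\ref{sec_examples} we derive this example, as well as the $K$-theoretic series of local $\bb P^2$ in every degree.

Several of our ideas have antecedents. Iterated residues of the kind above come from Joyce's vertex algebras and the wall-crossing conjecture of \cite{GJT}, now proven in \cite{BKLT}. Wall-crossing should give another route to the cases, such as local $\bb P^2$, in which it ends in an empty chamber. We do not use it, and we never need strictly semistable objects. The absence of poles in framing weights was exploited in \cite{Nek,FMR}. Theorem \ref{thm_ruled} is a relative of the Vafa-Intriligator formula \cite{MO}, and Bethe equations for 4-folds fibered over a curve appear in \cite{CZ}. Our method does not reach surfaces with $p_g>0$, such as the complete intersections in a sextic 4-fold.

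\section{Moduli spaces and invariants}\label{sec_setup}

\subsection{Two kinds of 4-folds}
Throughout, $X$ is one of the following.
\begin{itemize}
\item[(P)] A nonsingular projective 4-fold with $K_X\cong\sO_X$, with $H^i(\sO_X)=0$ for $0<i<4$, and with $H^*(X,\bb Z)$ torsion free. We impose the orientability condition of \cite{JU}, namely $\int_X a\cup\operatorname{Sq}^2a=0$ mod 2 for all $a\in H^3(X,\bb Z)$.
\item[(L)] A local surface $p\colon X=\Tot(N_1\oplus N_2)\to S$. Here $S$ is a nonsingular projective surface, the $N_i$ are line bundles, and $N_1\otimes N_2\cong K_S$. We assume that $X$ is \emph{super-rigid}, meaning that $H^1(N_1)=0$ and
\begin{equation}\label{eq_rigid}
H^0(N_1^a\otimes N_2^b\otimes M)=0\qquad\text{for all } M\in\Pic^0(S),\ a,b\ge0,\ a+b>0.
\end{equation}
\end{itemize}

\begin{lem}\label{lem_class}
In case (L) let $g=h^1(\sO_S)$. Then $H^*(N_i)=0$, $N_1\cdot N_2=2-2g$, and the zero section is the only compact integral surface in $X$. Either $S$ is rational, or $g\ge1$ and $S$ maps to a curve $C$ of genus $g$ with general fiber $f\cong\bb P^1$ and $N_1\cdot f=N_2\cdot f=-1$.
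\end{lem}
\begin{proof}
The first two claims follow from Serre duality and Riemann-Roch. A compact integral surface is finite over $S$. The two fiber coordinates on it have characteristic polynomials with coefficients in $H^0(N_i^k)=0$, so they vanish.

Taking $a=b$ in \eqref{eq_rigid} shows that all plurigenera vanish, so $S$ is rational or ruled. Let $g\ge1$. We have $N_1\cdot f+N_2\cdot f=-2$. If $N_i\cdot f\ge0$, the direct image of $N_i$ on $C$ is a nonzero bundle without cohomology. Its theta divisor in $\Pic^0(C)$ has nonzero class and hence is nonempty. This contradicts \eqref{eq_rigid}.
\end{proof}

Conversely, \eqref{eq_rigid} holds on any ruled surface if $N_i\cdot f=-1$, and it holds for $\sO(-1)\oplus\sO(-2)$ on $\bb P^2$. Super-rigidity is preserved if we blow up a point and add the exceptional curve to $N_1$.

\subsection{Stable pairs}
Put $Y=X$ in case (P) and $Y=S$ in case (L). In the second case we suppress $p_*$ and $p^*$. The \emph{class} of a compactly supported sheaf $F$ is $v=\Ch(F)\in H^*(Y,\bb Q)$. Classes lie in the lattice $\Lambda$ of Chern characters of topological $K$-classes on $Y$, where in case (P) we require $\Ch_0=\Ch_1=0$.

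Each $v$ has a surface class $\gamma(v)$ and an Euler characteristic $\chi(v)$. The Euler pairing on $X$ is $\lra{v,w}=\gamma(v)\cdot\gamma(w)$. In case (L) we write $d$ and $\beta$ for the rank and the first Chern class of $v$, so that $\gamma(v)=d[S]$.

Let $W$ be a direct sum of line bundles on $Y$. Let $P_W(v)$ be the moduli space of maps $s\colon W\to F$ with $\dim\operatorname{coker}s\le1$, where $F$ is zero or pure 2-dimensional, compactly supported, and of class $v$. It is a fine projective moduli space \cite{LeP}, \cite[Theorem 1.1, Lemma 2.10]{Lin}. In case (L) it is open and closed in the moduli space of a compactification of $X$, by Lemma \ref{lem_class}. We write $P(v)=P_{\sO}(v)$.

Let $\bb I=[W\to\bb F]$ be the universal pair, placed in degrees $0,1$. All $R\Hom$ complexes are taken relative to the moduli space. Put
$$\bb A=R\Hom(W,\bb F),\qquad \bb M=R\Hom_X(\bb F,\bb F)[1].$$
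If $W=L$ is a line bundle, $P_L(v)\cong P(vL^{-1})$ has the symmetric obstruction theory of \cite[\S4]{GJL} and \cite{BKP1}. Its virtual tangent complex is $R\Hom(\bb I,\bb I)_0[1]$, which has a filtration with graded pieces $\bb A$, $\bb M$, $\bb A^\vee[-2]$. The virtual cycle of $P(v)$ has dimension
$$\delta(v)=\chi(v)-\tfrac12\lra{v,v},$$
and it is zero by definition if $\lra{v,v}$ is odd.

\subsection{Orientations}
Suppose that a self-dual complex $\bb T\cong\bb T^\vee[-2]$ has a self-dual filtration with graded pieces $\bb G$, $\bb T'$, $\bb G^\vee[-2]$, in this or the opposite order. The choice of $\bb G$ identifies the orientations of $\bb T$ with those of $\bb T'$. These identifications respect direct sums, and exchanging the two outer pieces multiplies them by $(-1)^{\rk\bb G}$.

If $\bb T'=0$ we call $\bb G$ a \emph{half} of $\bb T$. We normalize as in \cite{OT}, so that a virtual normal bundle oriented by a half $\bb G$ has square root Euler class $e(\bb G)$. We orient all spaces of pairs by means of $\bb A$ and the following orientations of $\bb M$.

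\begin{lem}\label{lem_or}
For classes of even square there are orientations $o_v$ of $\bb M$ and signs $\epsilon(v,v')$ with the following property. On a direct sum $F\oplus F'$, the orientation $o_{v+v'}$ is $\epsilon(v,v')$ times the product of $o_v$, $o_{v'}$ and the orientation given by the half $R\Hom_X(F,F')[1]$ of the off-diagonal part. The signs form a normalized 2-cocycle with $\epsilon(v',v)=(-1)^{\lra{v,v'}}\epsilon(v,v')$. In case (L) we can take $\epsilon=1$.
\end{lem}
\begin{proof}
In case (P), by \cite[Theorem 1.15]{CGJ} as corrected in \cite[\S13]{JU}, there are orientations pulled back from the connected components of $\operatorname{Map}(X,BU\times\bb Z)$, and the comparison sign depends only on $v,v'$. The cocycle identity comes from a sum of three sheaves. The symmetry comes from exchanging the two halves.

In case (L), $X$ is the canonical bundle of $X_1=\Tot(N_1)$. Hence $R\Hom_{X_1}(F,F)[1]$ is a half of $\bb M$, and it defines an orientation \cite[\S8]{OT}. The corresponding sign is $-1$ to the power
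$$\chi_{X_1}(F',F)=\chi_S(F',F)-\chi_S(F',F\otimes N_1)\equiv(1-g)dd'+N_1\cdot(d\beta'+d'\beta)\pmod 2.$$
We define $o_v$ to be this orientation times $(-1)^{(1-g)\binom d2+(d-1)N_1\cdot\beta}$, which removes the sign.
\end{proof}

\subsection{Descendents}
Let $\sD$ be the free graded commutative $\bb Q$-algebra on symbols $\tau_k(\alpha)$ of degree $k\ge1$. They are linear in $\alpha\in H^*(Y,\bb Q)$, and $k\equiv\deg\alpha$ mod 2. Let $R$ be a graded commutative algebra and $c$ an even element of $H^*(Y)\widehat\otimes R$. We let $\tau_k(\alpha)(c)$ be the degree $k$ part of $\int_Y\alpha c$. This defines $\varphi(c)\in R$ for all $\varphi\in\sD$.

\begin{defn}
The descendent invariants are the linear functionals
$$Z_L(v)\colon\sD\to\bb Q,\qquad \varphi\mapsto\int_{[P_L(v)]^{\vir}}\varphi(\Ch\bb F).$$
We write $Z=Z_{\sO}$.
\end{defn}

Once the degree 0 part of $c$ is fixed, the generators of $\sD$ are coordinates for $c$. So every cohomological expression in Chern characters is a series of descendents.

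The variables $u,z,z_i$ have degree 2. For a $K$-class $G$ put $e_u(G)=\sum_ic_i(G)u^{\rk G-i}$. By Grothendieck-Riemann-Roch,
$$\mathsf a^L_u(c):=e_u\big(R\Hom(L,F)\big),\qquad \mathsf h_u(c,c'):=e_u\big(R\Hom_X(F,F')\big)$$
are Laurent series in $u^{-1}$ whose coefficients are descendents of $c=\Ch F$ and $c'=\Ch F'$. For $c=\sum w_ie^{z_i}$ and $c'=\sum w'_je^{z'_j}$ with $w_i,w_j'\in\Lambda$, they take the values
\begin{equation}\label{eq_values}
\mathsf a^L_u(c)=\prod_i(u+z_i)^{\chi(w_iL^{-1})},\qquad \mathsf h_u(c,c')=\prod_{i,j}(u+z'_j-z_i)^{\lra{w_i,w'_j}}.
\end{equation}

In case (L), the Koszul resolution gives $R\Hom_X(F,F')=R\Hom_S(F,F'\otimes(1-N_1)(1-N_2))$ in $K$-theory. The class $(1-N_1)(1-N_2)$ has Chern character $(2-2g)\pt$. Therefore, for a point $x\in S$,
\begin{equation}\label{eq_point}
\mathsf h_u(c,c')=e_u\big(F|_x^\vee\otimes F'|_x\big)^{2-2g}.
\end{equation}
This involves only the \emph{point descendents} $\tau_{2k}(\pt)$.

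\section{Pairs with two sections}\label{sec_two}

In this Section $W=L_1\oplus L_2$, and $\bb C^*$ acts on $P_W(v)$ by scaling $L_2$ with weight $u$.

\subsection{Classes of genus zero}
Write $\gamma'\le\gamma$ if both $\gamma'$ and $\gamma-\gamma'$ are classes of effective 2-cycles, possibly zero.

\begin{defn}
An effective class $\gamma$ has \emph{genus zero} if $H^2(\sO_Z)=0$ for every compact 2-dimensional subscheme $Z$ with $[Z]\le\gamma$. We call $(W,v)$ \emph{admissible} in either of the following situations:
\begin{itemize}
\item[(a)] $L_1=L_2=\sO$ and $\gamma(v)$ has genus zero;
\item[(b)] we are in case (L) with $g\ge1$, and $|L_1\cdot f-L_2\cdot f|\le1$.
\end{itemize}
\end{defn}

In case (L) every class has genus zero. Indeed, $H^2$ is right exact on $X$, and $H^2(\sO_X)=\bigoplus_{a,b\ge1}H^0(N_1^a\otimes N_2^b)^*=0$.

\begin{lem}\label{lem_van}
If $(W,v)$ is admissible then $\Ext^2(W,F)=0$ for all $(F,s)\in P_W(v)$. In case (P) there is a point $x\in X$ outside the supports of all these sheaves.
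\end{lem}
\begin{proof}
In situation (a), $F$ is built by extensions from two sheaves $\sO_Z$ with $[Z]\le\gamma(v)$ and a sheaf of dimension at most 1. So $H^2(F)=0$.

In situation (b), $F$ is generically generated over $S$ by the line bundles $L_j\otimes N_1^{-a}\otimes N_2^{-b}$ with $a,b\ge 0$. So on a general fiber every summand of $F\otimes L_i^{-1}$ has degree at least $-1$. The first higher direct image on $C$ is then torsion, and $H^2(F\otimes L_i^{-1})=0$.

In case (P), suppose the supports cover $X$. Then a 2-dimensional family of integral surfaces $Z$ with $[Z]\le\gamma(v)$ covers $X$. A resolution of its total space is generically finite over $X$, so it has an effective canonical divisor. By adjunction, a resolution of the general $Z$ has a nonzero 2-form. This gives $H^2(\sO_Z)\ne0$, a contradiction.
\end{proof}

\subsection{The obstruction theory}

\begin{prop}\label{prop_ob}
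Let $(W,v)$ be admissible. Then $P=P_W(v)$ has a $\bb C^*$-equivariant symmetric obstruction theory satisfying the isotropy condition of \cite{OT,Park}. Its virtual tangent complex $\bb T$ has a self-dual filtration with graded pieces $\bb A$, $\bb M$, $\bb A^\vee[-2]$. The fixed locus is
$$P^{\bb C^*}=\coprod_{v_1+v_2=v}P_{L_1}(v_1)\times P_{L_2}(v_2),$$
and the fixed part of the obstruction theory is the sum of those of the two factors.
\end{prop}

\begin{proof}
\emph{The complex.} In case (P) put $\bb V=R\Hom(\bb I,\bb I)[1]$. In case (L) we use a framing at infinity, as in \cite{AKL}. Let $\overline X=\bb P(N_1\oplus\sO)\times_S\bb P(N_2\oplus\sO)$, with boundary divisor $D$. Then $K_{\overline X}=\sO(-2D)$, and all direct images of $\sO(-D)$ on $S$ vanish. Put $\bb V=R\Hom_{\overline X}(\bb I,\bb I(-D))[1]$.

In both cases $\bb V$ is self-dual by Serre duality. The subcomplex $\bb F[-1]\subset\bb I$ gives it a self-dual filtration with graded pieces
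$$\bb A,\qquad\bb M\oplus\bb W,\qquad\bb A^\vee[-2].$$
In case (L) we have $\bb W=R\Hom(W,W(-D))[1]=0$, and we take $\bb T=\bb V$.

In case (P), $\bb W=\End(W)\otimes R\Gamma(\sO_X)\otimes\sO_P[1]$ consists of two dual pieces, in degrees $-1$ and $3$. We remove them as follows. Take $x$ as in Lemma \ref{lem_van}, and lift a generator of $H^4(\sO_X)$ to the local cohomology $H^4_x(\sO_X)$. Since $\bb I=W$ near $x$, this gives a map
$$\bb K:=\End(W)\otimes\sO_P[-3]\to\bb V.$$
It lands in the middle step of the filtration, and it identifies $\bb K$ with the degree 3 part of $\bb W$. The pairing on $\bb K$ is computed near $x$, where all the data are constant over $P$. It therefore has a constant null-homotopy, for degree reasons.

Let $\bb K^\perp$ be the fiber of $\bb V\to\bb K^\vee[-2]$, and let $\bb T=\bb K^\perp/\bb K$ be the isotropic reduction, formed in filtered complexes. It is self-dual. On graded pieces the reduction removes $\bb W$ and changes nothing else.

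\emph{The map to the cotangent complex.} Let $\bb D=R\Hom(\bb I,\bb F)$, which is an extension of $\bb M$ by $\bb A$. It maps to $\bb V$. In case (P) it is canonically orthogonal to $\bb K$, because $\bb F$ vanishes near $x$. So $\bb D$ maps to $\bb T$, and comparing graded pieces gives an exact triangle
\begin{equation}\label{eq_tri}
\bb D\to\bb T\to\bb A^\vee[-2].
\end{equation}
The complex $\bb D$ is the tangent complex of the derived moduli space of pairs, so it comes with an obstruction theory $\bb D^\vee\to\bb L_P$ \cite{STV}. Its fibers lie in degrees $\ge0$, since $\Ext^{-1}(I,F)=\Hom(\operatorname{coker}s,F)=0$ by purity.

By Lemma \ref{lem_van}, $\bb A$ has amplitude $[0,1]$. Thus $\bb T$ lies in degrees $\ge0$, and by self-duality it has amplitude $[0,2]$. The cone of $\bb T^\vee\to\bb D^\vee$ is $\bb A[3]$, which lies in degrees $\le-2$. So the composition $\bb T^\vee\to\bb D^\vee\to\bb L_P$ is an obstruction theory.

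\emph{Isotropy.} The pairing of $\bb T$ restricts on $\bb D$ to the pullback of the pairing of $\bb M$. The latter underlies a closed 2-form of degree $-2$ on the derived stack of sheaves \cite{PTVV,BD}. So the quadratic function on the intrinsic normal cone comes from a closed 2-form of degree $-2$ on $P$.

Any such function vanishes; compare \cite[Proposition 4.3]{OT} and \cite{Park2}. To see this, locally embed $P$ in a smooth affine scheme with ideal $J$. The Hodge filtered derived de Rham complex of $P$ maps to the de Rham complex of the formal neighborhood, filtered by the subcomplexes $J^{k-\bullet}\widehat\Omega^\bullet$. Our form is a class in $H^0$ of the second step. It maps to a function in $J^2\widehat\sO$ with zero differential, and the class of this function in $J^2/J^3$ is the quadratic function on the normal cone. A function in $J^2\widehat\sO$ with zero differential is zero.

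\emph{The fixed locus.} A fixed family splits into weight spaces, so it is a sum $\bb I_1\oplus\bb I_2e^u$ of pairs with one section each. The weight zero parts of $\bb V$, $\bb K$ and $\bb D$ split accordingly.

It remains to identify the construction for a single line bundle $W=L$. In case (L) the trace part of $\bb V$ is $R\Gamma(\sO(-D))[1]=0$, and the trace-free endomorphisms of $\bb I$ are supported away from $D$. In case (P) the reduction removes exactly the trace part. So $\bb T=R\Hom(\bb I,\bb I)_0[1]$ in both cases. The map $\bb D\to\bb T$ is the derivative of $(F,s)\mapsto I$, so our obstruction theory is the one given by the Atiyah class of $\bb I$ \cite{STV}.
\end{proof}

\subsection{The bilinear relation}
For two collections of functionals $Z_1(v),Z_2(v)$ on $\sD$, define
\begin{multline}\label{eq_star}
(Z_1*Z_2)(v)(\varphi)\\=\sum_{v_1+v_2=v}\epsilon(v_1,v_2)\,\big(Z_1(v_1)\otimes Z_2(v_2)\big)\left(\frac{\varphi(c_1+c_2e^u)\,\mathsf h_u(c_1,c_2)}{\mathsf a_{-u}^{L_2}(c_1)\,\mathsf a^{L_1}_u(c_2)}\right).
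\end{multline}
The functional $Z_i(v_i)$ acts on the descendents of $c_i$. In our applications the sum is finite and only classes of even square contribute. The result is a Laurent series in $u^{-1}$.

\begin{thm}\label{thm_bilinear}
If $(L_1\oplus L_2,v)$ is admissible, then $(Z_{L_1}*Z_{L_2})(v)(\varphi)$ is a polynomial in $u$ for every $\varphi\in\sD$.
\end{thm}
\begin{proof}
We may assume that $\lra{v,v}$ is even. Since $P_W(v)$ is projective, the equivariant integral of $\varphi(\Ch\bb F)$ over its virtual cycle is a polynomial in $u$. We compute it by virtual localization \cite[Theorem 7.1]{OT}, \cite[Proposition A.5]{Park}.

By Proposition \ref{prop_ob} and Lemma \ref{lem_or}, the orientation along a fixed component is $\epsilon(v_1,v_2)$ times the product of the orientations of the two factors and of the moving part. Here the moving part is oriented by
$$R\Hom(L_2,\bb F_1)e^{-u}+R\Hom(L_1,\bb F_2)e^u+R\Hom_X(\bb F_1,\bb F_2)[1]e^u.$$
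The inverse Euler class of this sum is the kernel in \eqref{eq_star}.

Finally, the virtual cycle of a product is the product of the virtual cycles. Indeed, after blowing up the zero sections of the two cones, the tautological sections lie in isotropic subbundles. By \cite[Lemma 4.5]{KP}, the claim then reduces to the formula $\sqrt e(E_1\oplus E_2)=\sqrt e(E_1)\sqrt e(E_2)$. Both sides of this formula are zero if the ranks are odd.
\end{proof}

\section{A Gopakumar-Vafa formula}\label{sec_GV}

In this Section $L_1=L_2=\sO$, and we write $\mathsf a_u=\mathsf a_u^{\sO}$.

\subsection{Uniqueness}
The two terms of \eqref{eq_star} with $v_1=0$ or $v_2=0$ involve the class $v$ itself, while the other terms involve smaller classes. The following Lemma shows that the relation nearly determines $Z(v)$.

\begin{lem}\label{lem_unique}
Fix $v$ of even square with $\lra{v,v}\ge2$, and let $\sigma=\tau_2(\alpha)$ with $\int_Y\alpha v=1$. Let $E$ be a functional on $\sD$ that vanishes outside degree $2\delta(v)$. Suppose that
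\begin{equation}\label{eq_diff}
E\left(\frac{\varphi(c)}{\mathsf a_{-u}(c)}\right)+E\left(\frac{\varphi(ce^u)}{\mathsf a_u(c)}\right)\in\bb Q[u]\qquad\text{for all }\varphi\in\sD.
\end{equation}
If $\lra{v,v}=2$ and $\delta(v)\ge 0$, suppose also that $E(\sigma^{\delta(v)})=0$. Then $E=0$.
\end{lem}
\begin{proof}
Write $\delta=\delta(v)$. We have $\sigma(ce^u)=\sigma(c)+u$. The components of $ce^{-\sigma}$ generate a subalgebra $\sD^0$ whose elements are invariant under $c\mapsto ce^u$, and $\sD=\sD^0[\sigma]$. It suffices to show that $E(\varphi_0\sigma^j)=0$ for $0\le j\le\delta$ and $\varphi_0\in\sD^0$ of degree $2(\delta-j)$.

Condition \eqref{eq_diff} is $\bb Q[u]$-linear, so we may apply it to
$$\varphi=\varphi_0\,\sigma^j(\sigma-u)^{j+1}.$$
Then $\varphi(ce^u)$ is divisible by $\varphi_0\sigma^{j+1}$, so the second term vanishes for degree reasons. The first term equals $E(\varphi_0\sigma^j)(-u)^{j+1-\chi(v)}$. Its exponent is
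$$j+1-\chi(v)=(j-\delta)+1-\tfrac12\lra{v,v}.$$
This is negative unless $j=\delta$ and $\lra{v,v}=2$, and that case is covered by the last hypothesis.
\end{proof}

\subsection{Iterated residues}
A \emph{root} is a class $w\in\Lambda$ with $\gamma(w)$ effective, $\lra{w,w}=2$ and $\chi(w)>0$. Fix a total order on the roots. For a sequence $\mathbf w=(w_1,\dots,w_k)$ of roots put
$$\Delta_{\mathbf w}(z)=\prod_{j=2}^k\epsilon(w_1+\dots+w_{j-1},w_j)\prod_{i<j}(z_j-z_i)^{\lra{w_i,w_j}}.$$
By Lemma \ref{lem_or}, this rational function is unchanged when the pairs $(w_i,z_i)$ are permuted. Given numbers $n_w$, define
\begin{equation}\label{eq_Phi}
\Phi(v)(\varphi)=\sum_{\substack{w_1\le\dots\le w_k\\ \sum w_i=v}}\frac{n_{w_1}\cdots n_{w_k}}{|\Aut\mathbf w|}\Res_{z_k=0}\cdots\Res_{z_1=0}\ \varphi\Big(\sum_iw_ie^{z_i}\Big)\frac{\Delta_{\mathbf w}(z)}{\prod_iz_i^{\chi(w_i)}},
\end{equation}
provided the sum has finitely many nonzero weights. Here $|\Aut\mathbf w|$ is the product of the factorials of the multiplicities in $\mathbf w$. The function $\Delta_{\mathbf w}$ is homogeneous of degree $\frac12\lra{v,v}-k$ in the $z_i$, so $\Phi(v)$ vanishes outside degree $2\delta(v)$.

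\begin{lem}\label{lem_gas}
For any such numbers $n_w$, the series $(\Phi*\Phi)(v)(\varphi)$ is a polynomial in $u$.
\end{lem}
\begin{proof}
Fix $\mathbf w$ and integrate
$$\varphi\Big(\sum_iw_ie^{z_i}\Big)\frac{\Delta_{\mathbf w}(z)}{\prod_iz_i^{\chi(w_i)}(z_i-u)^{\chi(w_i)}}$$
over circles with $|u|<|z_1|<\dots<|z_k|$. Expanding in the $u/z_i$ and using homogeneity, we see that the result is a polynomial in $u$.

Now shrink the contour of $z_1$ to two small circles around $0$ and $u$. Then do the same for $z_2,z_3,\dots$, with increasing radii. No pole is crossed. We obtain a sum over the splittings of $\mathbf w$ into two subsequences $\mathbf w'$ and $\mathbf w''$, with iterated residues at $0$ and at $u$ respectively.

Shift the variables of $\mathbf w''$ by $u$. By the cocycle identity and \eqref{eq_values}, $\Delta_{\mathbf w}$ becomes $\epsilon(v_1,v_2)\Delta_{\mathbf w'}\Delta_{\mathbf w''}\mathsf h_u$, where $v_1$ and $v_2$ are the sums of the two subsequences. The additional factors in the denominator become $\mathsf a_{-u}(c_1)\mathsf a_u(c_2)$. Each pair $(\mathbf w',\mathbf w'')$ occurs $|\Aut\mathbf w|/(|\Aut\mathbf w'||\Aut\mathbf w''|)$ times. So the weighted sum over $\mathbf w$ is exactly \eqref{eq_star}.
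\end{proof}

Call an effective class $\gamma$ \emph{positive} if $\gamma'^2>0$ for all $0\ne\gamma'\le\gamma$.

\begin{thm}\label{thm_GV}
Let $\gamma$ be a positive class of genus zero. There are unique integers $n_w$, indexed by the roots with $\gamma(w)\le\gamma$, such that
$$Z(v)=\Phi(v)\qquad\text{for all } v \text{ with }\gamma(v)\le\gamma.$$
\end{thm}
\begin{proof}
We use induction on the degree of $\gamma(v)$. The case $\gamma(v)=0$ is trivial, and both sides vanish if $\lra{v,v}$ is odd.

If $v$ is a root, the term $k=1$ of $\Phi(v)(\sigma^{\delta(v)})$ equals $n_v$, and all other terms are already defined. So exactly one value of $n_v$ makes $Z(v)$ and $\Phi(v)$ agree on $\sigma^{\delta(v)}$.

Inductively, $n_w\ne0$ implies that $w$ is a sum of classes $v_i\ne 0$ with $P(v_i)\ne\emptyset$. A given $v$ has finitely many such decompositions. Indeed, their length $k$ is bounded, and they label fixed loci in the finite type scheme $P_{\sO^{\oplus k}}(v)$. So the sum \eqref{eq_Phi} is finite.

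Now let $E=Z(v)-\Phi(v)$. Subtract the relation of Lemma \ref{lem_gas} from that of Theorem \ref{thm_bilinear}. The terms with $v_1,v_2\ne0$ cancel by induction, and what remains is \eqref{eq_diff}. Lemma \ref{lem_unique} gives $E=0$.

It remains to prove integrality. In case (L) the numbers $n_w$ are computed in Theorem \ref{thm_rational}, so assume (P). A root $v$ is primitive, and the index pairing on $K^0(X)$ is unimodular. So there is a topological $K$-class $G$ with $\chi(v\cdot G)=1$. We may take $\sigma$ to be the first Chern class of the index of $\bb F\otimes G$. This class is integral, and so is the virtual class in homology \cite{OT2}. Hence $Z(v)(\sigma^{\delta(v)})\in\bb Z$.

On the other side, $\sigma(\sum w_ie^{z_i})=\sum\chi(w_i\cdot G)z_i$. In each block of $m$ equal roots, the expanded integrand of \eqref{eq_Phi} is the square of the Vandermonde determinant times a symmetric series with integer coefficients. The $m!$ terms of one Vandermonde factor therefore contribute equally. So each residue is divisible by $|\Aut\mathbf w|$, and $n_v\in\bb Z$ by induction.
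\end{proof}

\subsection{Contractions and determinants}

\begin{cor}\label{cor_small}
In case (P), let $\pi\colon X\to X_0$ be a birational morphism to a projective variety, with finitely many 2-dimensional fibers and no larger ones. Then Theorem \ref{thm_GV} applies to the class of every effective 2-cycle contained in these fibers.
\end{cor}
\begin{proof}
Let $\gamma$ be such a class, and let $H$ and $H_0$ be ample on $X$ and $X_0$. An effective cycle of class $\gamma'\le\gamma$ has degree zero against $H\cdot\pi^*H_0$, so it also lies in the fibers. For a subscheme $Z$ supported on them, $H^2(\sO_Z)$ is a quotient of $R^2\pi_*\sO_X=R^2\pi_*K_X$. This vanishes by the Grauert-Riemenschneider theorem. Positivity is the Hodge index theorem for semismall maps \cite[\S2.4]{dCM}.
\end{proof}

For example, a general anticanonical divisor in $\bb P(\sO\oplus\sO(1)^{\oplus2})\to\bb P^3$, the bundle of rank one quotients, is of type (P). It has such a contraction, whose exceptional locus is a quadric surface of self-intersection 2.

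Now suppose that $\gamma^2=2$, that every $d\gamma$ has genus zero, and that the only classes $\le d\gamma$ are integer multiples of $\gamma$. On the lattice of classes with $\gamma(v)\in\bb Z\gamma$ the cocycle $\epsilon$ is symmetric, hence a coboundary. We change the orientations so that $\epsilon=1$.

Choose $\alpha$ such that $\gamma(v)=(\int_Y\alpha v)\gamma$ on this lattice. Put $t(z)=\sum_{k\ge1}t_kz^k/k!$ and
$$\mathsf Z_d=\sum_{\gamma(v)=d\gamma}x^v\,Z(v)\Big(\exp\sum_{k\ge1}t_k\tau_{2k}(\alpha)\Big),\qquad \mu(z)=\sum_{\gamma(w)=\gamma}n_w\,x^wz^{-\chi(w)}.$$

\begin{cor}\label{cor_toda}
We have
$$\mathsf Z_d=\det\Big(\Res_{z=0}z^{i+j}e^{t(z)}\mu(z)\Big)_{0\le i,j<d},\qquad \mathsf Z_d\,\partial_{t_1}^2\mathsf Z_d-(\partial_{t_1}\mathsf Z_d)^2=\mathsf Z_{d+1}\mathsf Z_{d-1}.$$
\end{cor}
\begin{proof}
Here $\Delta_{\mathbf w}=\prod_{i<j}(z_j-z_i)^2$, so Theorem \ref{thm_GV} reads
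$$\mathsf Z_d=\frac1{d!}\Res_{z=0}\prod_{i<j}(z_j-z_i)^2\prod_{i=1}^de^{t(z_i)}\mu(z_i).$$
Expanding the two Vandermonde determinants gives the first formula. The operator $\partial_{t_1}$ raises $i+j$ by one, so the second formula is the Desnanot-Jacobi identity.
\end{proof}

\section{Local surfaces}\label{sec_local}

In this Section we are in case (L), with the orientations of Lemma \ref{lem_or}.

\subsection{Degree one}
Define integers $\kappa_m$ by
$$\sum_{m\ge0}\kappa_mz^m=\prod_{j\ge1}(1-z^j)^{2-2g-e(S)}.$$
Let $\xi\in H^1(S)\otimes H^1(\Pic^0S)$ be the first Chern class of the normalized Poincar\'e bundle. The following is a form of the calculation in \cite[\S5.2]{GJL}.

\begin{prop}\label{prop_one}
Let $w=e^\beta-m\,\pt$ with $m\ge0$. Suppose that $H^2(M\otimes L^{-1})=0$ for all line bundles $M$ of class $\beta$. Then
$$Z_L(w)(\varphi)=\kappa_m\Res_{z=0}\int_{\Pic^0S}\frac{\varphi(we^{\xi+z})}{\mathsf a^L_z(we^\xi)}.$$
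\end{prop}
\begin{proof}
A rank one torsion free sheaf $F$ on $S$ has no nonzero maps $F\to F\otimes N_i$. So $P_L(w)$ is the moduli space of pairs on $S$. Let $\bb F_0$ be the universal sheaf for $\Pic^\beta(S)\times S^{[m]}$, and write $R\Hom(L,\bb F_0)=[A^0\to A^1]$. Then $P_L(w)$ is the zero locus of a section of $A^1(1)$ on the bundle of lines in $A^0$, and $\bb F=\bb F_0(1)$.

Let $\bb C^*$ act on $N_1$ and $N_2$ with weights $1$ and $-1$. It acts trivially on $P_L(w)$. As in \cite[Lemma 5.2, Proposition 5.4]{GJL}, localization and passage to the nonequivariant limit give
$$[P_L(w)]^{\vir}=e(E)\cap[P_L(w)]_S,\qquad E|_{\mathcal I}=\Ext^1_S(\mathcal I,\mathcal I\otimes N_1).$$
Here $E$ is a bundle of rank $2m$ on $S^{[m]}$, and $[P_L(w)]_S$ is the Behrend-Fantechi cycle of pairs on $S$. The sign is positive, because the half used in Lemma \ref{lem_or} has fixed part $R\Hom_S(\bb F,\bb F)[1]$ and moving part $E[-1]$.

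The cycle $[P_L(w)]_S$ agrees with the virtual cycle of the zero locus above, since the two virtual tangent classes agree \cite{Sie}. The class $e(E)$ has top degree on $S^{[m]}$. By \cite[Corollary 1]{CO} its integrals have generating series $\prod_j(1-z^j)^{-c_2(T_S\otimes N_1)}$, and $c_2(T_S\otimes N_1)=e(S)-2+2g$.\footnote{For $m=1$ we have $E=T_S\otimes N_1$. For local $\bb P^2$ the exponent is thus $c_2(T(-1))=1$. The value 7 printed in \cite[\S5.1]{GJL} is $c_2(T(1))$.} Integrating over the projective bundle gives the residue.
\end{proof}

\subsection{Rational surfaces}

\begin{thm}\label{thm_rational}
Let $S$ be rational and let $v$ have rank $d$. Then
$$Z(v)(\varphi)=\frac1{d!}\sum\ \Res_{z=0}\ \varphi\Big(\sum_{i=1}^dw_ie^{z_i}\Big)\prod_{i<j}(z_j-z_i)^2\prod_{i=1}^d\kappa_{m_i}z_i^{\,m_i-\chi(\sO_S(\beta_i))}.$$
The sum is over all sequences $w_i=e^{\beta_i}-m_i\pt$ with $\sum w_i=v$, where $m_i\ge0$ and each $\beta_i$ is effective or zero.
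\end{thm}
\begin{proof}
Here $[S]^2=2$, so Theorem \ref{thm_GV} applies in every degree and all roots have rank one. Let $w=e^\beta-m\,\pt$ be a root. If $m\ge0$ and $\beta$ is effective or zero, Proposition \ref{prop_one} gives $n_w=\kappa_m$. Otherwise $P(w)$ is empty and $n_w=0$. The terms of the displayed sum with some $\chi(w_i)\le0$ have no residue.
\end{proof}

\subsection{Ruled surfaces}
Let $g\ge1$. We use the monomials $x^v=r^d\nu^\beta q^{\chi(v)}$, where $\nu^\beta$ lies in the group ring of $H^2(S,\bb Z)$, and we put $Q=\nu^f$. Fix a complement $\Gamma$ of $\bb Zf$ in $H^2(S,\bb Z)$. Let $\theta$ be the theta class of $\Pic^0S=\Pic^0C$, so that $\xi^2=-2f\theta$.

Let $\ell=\sum t_i\tau_i$ be a finite linear combination of generators of $\sD$, where $t_i$ is a variable of the same parity as $\tau_i$. We work modulo an arbitrary power of the ideal generated by the $t_i$. The insertions $e^\ell$ encode all descendents. Let $T$ be the even part of the resulting quotient of $\bb C[\Gamma][r,q^{\bb Q},t_i]$.

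Fix a line bundle $L$. Let $k$ be an integer, which we call the \emph{level}, and put $n=k+1-L\cdot f$. For $w=e^\beta-m\,\pt$ with $\beta\cdot f=k$, the classes $wf=f+k\,\pt$ and $w\xi$ depend only on $k$. So we can define polynomials
$$\lambda_k(z)=\ell(wfe^z),\qquad\psi_k(z)=\ell(w\xi e^z).$$
Put
\begin{align*}
Y_k(z)&=Qq^{k+1}e^{\lambda_k(z)}z^{-n},\qquad\qquad h_k(z)=-Y_k'(z)/Y_k(z),\\
\Theta_k(z)&=\sum_{\substack{\beta\in\Gamma,\ \beta\cdot f=k\\ m\ge0}}\kappa_m\,x^w\,e^{\ell(we^z)}z^{-\chi(wL^{-1})},\\
\omega_k(z)&=\frac{\Theta_k(z)}{h_k(z)}\int_{\Pic^0S}\exp\big(\psi_k(z)+h_k(z)\theta\big).
\end{align*}
The intersection form on $f^\perp/f$ is negative definite, so $\Theta_k$ is a Laurent series in $z$. Using a symplectic basis of $H^1(\Pic^0S)$, we find
\begin{equation}\label{eq_jac}
\int_{\Pic^0S}\exp(\psi_k+h_k\theta)=\prod_{i=1}^g\big(h_k+b_i(z)\big),\qquad b_i(z)^2=0.
\end{equation}
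Here each $b_i$ is, up to sign, a product of two odd coefficients of $\psi_k$.

For $n\ge1$, the equation $Y_k(z)=1$ has $n$ solutions of the form
$$z=\zeta\,(Qq^{k+1})^{1/n}\big(1+O(Q^{1/n})\big),\qquad\zeta^n=1.$$
We call them the \emph{Bethe roots} of level $k$. Let $\mathcal B_L$ be the set of Bethe roots $a=(k_a,z_a)$ of all levels $k\ge L\cdot f$. The differences $z_a-z_b$ are invertible Puiseux series in $Q$.

\begin{thm}\label{thm_ruled}
For every line bundle $L$,
\begin{equation}\label{eq_ruled}
\sum_vx^v\,Z_L(v)(e^\ell)=\sum_{\substack{A\subset\mathcal B_L\\ \text{finite}}}\ \prod_{a\in A}\omega_{k_a}(z_a)\prod_{\{a,b\}\subset A}(z_a-z_b)^{2-2g}.
\end{equation}
\end{thm}

For fixed $d=|A|$ and $\beta\cdot f=\sum k_a$, the sum on the right is finite. It is symmetric in the roots of each level, so it is a Laurent series in $Q$ with integral exponents. Hence the right side of \eqref{eq_ruled} equals $\sum_vx^v\Phi_L(v)(e^\ell)$ for certain functionals $\Phi_L(v)$. To prove the Theorem we first show that these satisfy the bilinear relation.

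\begin{lem}\label{lem_sym}
Let $R$ be a commutative $\bb Q$-algebra and $P(z)=\prod_{a=1}^n(z-z_a)$, where the $z_a$ are indeterminates. Let $b_1,\dots,b_g\in R[z]$ have square zero, and let $G$ be a symmetric polynomial over $R$ in $d$ variables. Then
$$\sum_{|A|=d}G(z_A)\,\Delta(z_A)^{2-2g}\prod_{a\in A}\frac{\prod_{i=1}^g(P'(z_a)+b_i(z_a))}{P'(z_a)}$$
is a symmetric polynomial in $z_1,\dots,z_n$. Here $\Delta$ is the Vandermonde determinant.
\end{lem}
\begin{proof}
Let $b$ be one of the $b_i$. Put $\varepsilon=z_1-z_2$ and $V(z)=P(z)/((z-z_1)(z-z_2))$. Since $b^2=0$,
\begin{multline*}
(P'(z_1)+b(z_1))(P'(z_2)+b(z_2))\\
=-\varepsilon^2V(z_1)V(z_2)+\varepsilon\big(V(z_1)b(z_2)-V(z_2)b(z_1)\big)-\tfrac12\big(b(z_1)-b(z_2)\big)^2.
\end{multline*}
This is divisible by $\varepsilon^2$. Hence $\prod_{a\in A}(P'(z_a)+b(z_a))$ is divisible by $\Delta(z_A)^2$.

Also $\prod_{a\in A}P'(z_a)=\pm\Delta(z_A)^2\prod_{a\in A,\,c\notin A}(z_a-z_c)$. So the sum in the statement has at most simple poles along the diagonals. As it is symmetric, it has no poles.
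\end{proof}

\begin{prop}\label{prop_bethe}
If $|L_1\cdot f-L_2\cdot f|\le1$, then $(\Phi_{L_1}*\Phi_{L_2})(v)(\varphi)$ is a polynomial in $u$ for all $v$ and $\varphi$.
\end{prop}
\begin{proof}
Put $n_j=k+1-L_j\cdot f$ and $p_k(z)=z^{n_1}(z-u)^{n_2}$. We only need the levels at which some $n_j$ is positive. At such a level both $n_j$ are nonnegative.

We claim that $\sum_vx^v(\Phi_{L_1}*\Phi_{L_2})(v)(e^\ell)$ is the right side of \eqref{eq_ruled} after the replacements
\begin{equation}\label{eq_replace}
z^{-n}\ \rightsquigarrow\ p_k(z)^{-1},\qquad z^{-\chi(wL^{-1})}\ \rightsquigarrow\ z^{-\chi(wL_1^{-1})}(z-u)^{-\chi(wL_2^{-1})}
\end{equation}
in $Y_k$ and $\Theta_k$. The new equation $Y_k=1$ has $n_1$ roots near $0$ and $n_2$ roots near $u$.

To see this, note that $1/\mathsf a^{L_2}_{-u}(c)$ is a character of $v$ times the exponential of a linear series of descendents. Inserting it in $\Phi_{L_1}$ therefore rescales the monomials $x^v$ and shifts $\ell$. By \eqref{eq_values} the effect is \eqref{eq_replace}, expanded near $z=0$. The polynomial $\psi_k$ does not change, because only even descendents are involved. In the same way, inserting $e^{\ell(ce^u)}/\mathsf a^{L_1}_u(c)$ in $\Phi_{L_2}$ gives the same expressions in the variable $z+u$.

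The variables dual to the point descendents do not occur in $\lambda_k$ or $\psi_k$. So inserting $\tau_{2j}(\pt)$ multiplies the term indexed by $A$ by $\sum_{a\in A}z_a^j/j!$. By \eqref{eq_point}, the factor $\mathsf h_u$ then supplies $(z_a-z_b)^{2-2g}$ for each $a$ near $0$ and each $b$ near $u$. This proves the claim.

We must show that, for fixed $d$ and $\beta\cdot f$, the new sum lies in $R=R_0[Q^{-1}]$, where $R_0=T[u][[Q]]$. The coefficients of $\lambda_k$ are nilpotent. Hence
$$p_k(z)-Qq^{k+1}e^{\lambda_k(z)}=U_k(z)P_k(z)$$
for a unit $U_k\in R_0[z]$ and a monic $P_k\in R_0[z]$ of degree $n_1+n_2$. The roots of $P_k$ are the new Bethe roots of level $k$. In the finite free $R_0$-algebra $B_k=R_0[z]/(P_k)$, the element $p_k$ is $Q$ times a unit. In particular, $z(z-u)$ is topologically nilpotent there. We need three facts.
\begin{itemize}
\item[(i)] $\Theta_k$ defines an element of $B_k[Q^{-1}]$. The series converges because both exponents in \eqref{eq_replace} tend to $+\infty$. If $n_j>0$, the corresponding factor $z$ or $z-u$ is invertible. If $n_j=0$, then $wL_j^{-1}$ has degree $-1$ on $f$. So $\chi(wL_j^{-1})\le0$, and no negative power of that factor occurs.
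\item[(ii)] In $B_k[Q^{-1}]$ we have $h_k=U_kP_k'/(Qq^{k+1}e^{\lambda_k})$, which is a unit times $P_k'$.
\item[(iii)] For $k'>k$, the image of $P_{k'}$ in $B_k[Q^{-1}]$ is a unit. Indeed, modulo nilpotents it equals $Qq^{k+1}\big((z(z-u))^{k'-k}-q^{k'-k}\big)$. So the inverse of the difference of two roots of different levels is a polynomial in these two roots over $R$.
\end{itemize}
Fix the number of elements of $A$ at each level. By these facts and \eqref{eq_jac}, the sum over the subsets of each level has the form in Lemma \ref{lem_sym}. We apply that Lemma to one level after another. The result is a polynomial over $R$ in the coefficients of the $P_k$, so it lies in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ruled}]
We prove $Z_L(v)=\Phi_L(v)$ for all $L$ by induction on the rank $d$. The case $d=0$ is trivial.

Let $d=1$. Both sides vanish at the levels with $n\le0$. At the other levels Proposition \ref{prop_one} applies. We have
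$$\ell(we^{\xi+z})=\ell(we^z)+\psi_k(z)-\lambda_k'(z)\theta,\qquad \mathsf a^L_z(we^\xi)=z^{\chi(wL^{-1})}e^{-n\theta/z}.$$
Replacing $w$ by $we^f=w+wf$ multiplies the integrand, including the monomial $x^w$, by $Y_k$. So the level $k$ part of the left side of \eqref{eq_ruled} is
$$\sum_{j\in\bb Z}\Res_{z=0}\ Y_k(z)^j\,\omega_k(z)\,h_k(z)\,dz.$$
In the coordinate $\tilde z=ze^{-\lambda_k(z)/n}$ we have $Y_k=Qq^{k+1}\tilde z^{-n}$ and $h_k\,dz=n\,d\tilde z/\tilde z$. So this is the sum of $\omega_k$ over the solutions of $\tilde z^n=Qq^{k+1}$, as required.

Let $d\ge2$ and fix $v$. Suppose first that $d\,L\cdot f\ge\beta\cdot f$. There is only one Bethe root at the lowest level $L\cdot f$, so $\Phi_L(v)=0$. For a pair in $P_L(v)$, some $d$ of the line bundles $L\otimes N_1^{-a}\otimes N_2^{-b}$ give a basis of $F$ at the generic point of $S$. Taking determinants, we get $\beta\cdot f\ge d\,L\cdot f+d-1$. So $P_L(v)$ is empty, and $Z_L(v)=0$ as well.

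We treat the remaining line bundles by descending induction on their fiber degree. Let $d\,L_1\cdot f<\beta\cdot f$, and choose $L_2$ with $L_2\cdot f=L_1\cdot f+1$. Replacing $L_2$ by $L_2(-f)$ increases $\chi(vL_2^{-1})$ by $\beta\cdot f-d\,L_1\cdot f>0$. So we may assume that $\chi(vL_2^{-1})>0$.

Subtract the relation of Proposition \ref{prop_bethe} from that of Theorem \ref{thm_bilinear}. By the two induction hypotheses, only the term with $v_2=0$ survives. Thus
$$\big(Z_{L_1}(v)-\Phi_{L_1}(v)\big)\big(\varphi/\mathsf a^{L_2}_{-u}\big)$$
is a polynomial in $u$. But it contains only negative powers of $u$, so it vanishes. Its coefficient of $(-u)^{-\chi(vL_2^{-1})}$ is $(Z_{L_1}(v)-\Phi_{L_1}(v))(\varphi)$.
\end{proof}

\section{Examples}\label{sec_examples}

\subsection{Local $\bb P^2$}
Let $X=\Tot(\sO_{\bb P^2}(-1)\oplus\sO_{\bb P^2}(-2))$, and write $[y]=y^{1/2}-y^{-1/2}$. Following \cite{BKP2}, consider the series of Nekrasov genera
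$$\mathsf G_d=\sum_{\rk v=d}Q^{\deg\beta+3d/2}q^{\chi(v)}\,\chi\Big(P(v),\ \widehat\sO^{\vir}\otimes\widehat\Lambda^\bullet(\bb A\otimes y^{-1})\Big),$$
where $\widehat\Lambda^\bullet V=\Lambda_{-1}V\otimes(\det V)^{-1/2}$. Here $\kappa_m$ is the number of partitions of $m$. Put
$$\mu(z)=\sum_{a\ge0}Q^{a+3/2}(q/z)^{(a+1)(a+2)/2}\prod_{j\ge1}\frac1{1-(z/q)^j}.$$

\begin{cor}\label{cor_P2}
For all $d\ge1$,
$$\mathsf G_d=[y]^{d^2}\det\left(\Res_{z=0}\frac{z^{i+j}\,\mu(z)}{(1+y^{1/2}z)^d(1+y^{-1/2}z)^d}\right)_{0\le i,j<d}.$$
\end{cor}
\begin{proof}
By virtual Riemann-Roch \cite[Theorem 6.1]{OT}, each coefficient is the integral of $\sqrt{\operatorname{td}}(\bb T)\Ch\widehat\Lambda^\bullet(\bb Ay^{-1})$. This is a series of descendents, since $\bb T=\bb A+\bb A^\vee+\bb M$ in $K$-theory. Evaluating it on $\sum w_ie^{z_i}$ in Theorem \ref{thm_rational} gives
$$\mathsf G_d=\frac1{d!}\Res_{z=0}\prod_{i<j}[e^{z_j-z_i}]^2\prod_i\mu(\zeta_i)\,dz_i,\qquad\zeta_i=\frac{[e^{z_i}]}{[ye^{-z_i}]}.$$
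Put $H(\zeta)=(1+y^{1/2}\zeta)(1+y^{-1/2}\zeta)$. Then $e^{z_i}=(1+y^{1/2}\zeta_i)/(1+y^{-1/2}\zeta_i)$, and so
$$[e^{z_j-z_i}]^2=\frac{[y]^2(\zeta_j-\zeta_i)^2}{H(\zeta_i)H(\zeta_j)},\qquad dz_i=\frac{[y]\,d\zeta_i}{H(\zeta_i)}.$$
Now expand the Vandermonde determinants in the $\zeta_i$.
\end{proof}

For $d=1$ this recovers the stable pair formula of \cite[Example 1.11]{BKP2}, up to orientation. For $d=4$ write
$$\sum_ie_iz^i=(1+qy^{1/2}z)^{-4}(1+qy^{-1/2}z)^{-4}\prod_{j\ge1}(1-z^j)^{-1}.$$
The determinant gives $\mathsf G_4=-[y]^{16}q^{16}Q^{11}(1+\mathsf c\,Q+\cdots)$, where
\begin{align*}
\mathsf c&=2e_4-e_1e_3+2e_3-2e_1e_2+e_1^3-e_2\\
&=8-4(y^{1/2}+y^{-1/2})q+4(y+y^{-1})q^2-4(y^{3/2}+y^{-3/2})q^3\\
&\qquad-10(y^2+8y+12+8y^{-1}+y^{-2})q^4.
\end{align*}
Up to the orientation of each moduli space, these are the six coefficients found by toric localization in \cite[Example 1.12]{BKP2}.

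\subsection{Products $\bb P^1\times C$}
Let $S=\bb P^1\times C$ with $g\ge1$ and $N_i\cdot f=-1$. Let $\Gamma$ be spanned by the class of $\pt\times C$, and write $\nu$ for the corresponding monomial. Take $\ell=\sum_kt_k\tau_{2k}(\pt)$. Then $\lambda_k=\psi_k=0$, and the Bethe roots of level $n-1$ are $z=q\rho$ with $\rho^n=Q$. Theorem \ref{thm_ruled} becomes
\begin{multline*}
\sum_vx^vZ(v)(e^\ell)=\sum_Aq^{(1-g)|A|^2}\prod_{\{\rho,\rho'\}\subset A}(\rho-\rho')^{2-2g}\\
\times\prod_{(n,\rho)\in A}r\,\nu^{n-1}e^{t(q\rho)}\Big(n\rho^{n-1}\prod_{j\ge1}(1-\rho^j)^2\Big)^{g-1}.
\end{multline*}
Setting $t=0$ gives the formula in the Introduction.

For $g=1$ that formula is $\prod_{n\ge1}(1+r\nu^{n-1})^n$, which is the stable pair series of the resolved conifold after a change of variables. For odd $g$, the coefficient of $r^2\nu q^{4-4g}$ begins with $2^gQ^{(1-g)/2}$. Double structures on $S$ in this class correspond to line subbundles of a rank 2 bundle on $C$. The coefficient $2^g$ is the classical number of maximal line subbundles of a general such bundle.

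\end{document}
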